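\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\setlist[enumerate]{label={\rm(\alph*)}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cD}{\overline{\mathbb{D}}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ops}{\mathbb{L}}
\newcommand{\dns}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

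\begin{document}

\title[Harmonic extensions and totally positive kernels]{Harmonic extension technique for operators with totally positive kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which operators on the unit circle are Dirichlet-to-Neumann maps of second-order elliptic equations in the disc, assuming neither symmetry nor any invariance of the coefficients. Three classes coincide: the Dirichlet-to-Neumann maps of possibly degenerate equations with measure coefficients; the limits of such maps for smooth, uniformly elliptic equations; and the L\'evy-type operators whose jump kernel has non-negative circular minors. For translation-invariant operators the last condition means that the kernel is completely monotone, and we recover the class found by Kwa\'snicki. For symmetric operators it is the determinant condition of Ingerman and Morrow, which therefore describes the closure of the set of Dirichlet-to-Neumann maps of scalar conductivities. Unlike in the translation-invariant setting, the coefficients need not be unique.
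\end{abstract}

\maketitle

\section{Introduction}

This article describes all non-local operators $K$ on the unit circle $\T$ that are Dirichlet-to-Neumann maps for an elliptic equation
\begin{equation}\label{eq:pde}
 \nabla\cdot(\sigma(z)\nabla u(z))=0
\end{equation}
in the unit disc $\D$. The matrix $\sigma$ need not be symmetric, and it may depend on both coordinates. If $u$ is the solution with boundary values $f$, and $\nn$ is the outer normal, then $Kf=-\nn\cdot\sigma\nabla u$. We record $K$ through the bilinear form
\begin{equation}\label{eq:form}
 \E(f,g)=-\int_\T g\,Kf=\int_\D\nabla G\cdot\sigma\nabla u ,
\end{equation}
where $G$ is any smooth extension of $g$. We prove that, once degenerate coefficients are admitted, these are exactly the L\'evy-type operators whose jump kernel $\nu$ satisfies
\begin{equation}\label{eq:tp0}
 \det\bigl(\nu(x_i,y_j)\bigr)_{i,j=1}^m\ge0\quad\text{whenever $x_1,\dots,x_m,y_m,\dots,y_1$ are in cyclic order.}
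\end{equation}
The same class is the closure of the set of maps that come from smooth, uniformly elliptic equations. The precise statement is Theorem~\ref{thm:main}.

Our starting point is a theorem of Kwa\'snicki~\cite{K} on equations in a half-plane whose coefficients depend only on the distance to the boundary. It puts these equations, suitably reduced, in bijection with L\'evy operators whose kernel is completely monotone on each half-line. It rests on the spectral theory of Eckhardt and Kostenko~\cite{EK}, and it extends the symmetric results of~\cite{CS,KM}. The case of coefficients depending on both variables is posed in~\cite{K} as an open problem, even for symmetric equations.

For smooth scalar conductivities, Ingerman and Morrow~\cite{IM} proved that~\eqref{eq:tp0} is necessary, and this is the conjectured answer in the symmetric case. Necessity for non-reversible Markov chains and diffusions goes back to Fomin~\cite{F}. Sufficiency is known for finite resistor networks, by the work of Colin de Verdi\`ere~\cite{CdV} and of Curtis, Ingerman and Morrow~\cite{CIM}. In the continuum we know only of results for special classes, such as layered conductivities~\cite{I} and Riemannian metrics~\cite{S}; see~\cite{CMMS} for a recent account and for a necessary condition in the radial case.

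The proof borrows several ideas. Harmonic coordinates~\cite{AN} were used in~\cite{DDO} to represent symmetric conductivities by convex functions, and a convergence theorem for networks in these coordinates is proved in~\cite{BCLR} under uniform convexity. We need compactness with no ellipticity bounds and no symmetry, and we identify limits by Minty's monotonicity argument. Lam~\cite{L} embedded resistor networks in the non-negative Grassmannian, and circular minors of symmetric matrices are related to positivity tests there in~\cite{BGK}. We need a non-symmetric version, for which we use a contracting flow in the spirit of~\cite{GKL}. Our filling of a polygon by triangles is akin to Galashin's construction of t-embeddings~\cite{G}, and the determinant identity behind it is familiar from the theory of the amplituhedron~\cite{AT}.

\subsection{Reduction}

Let $J$ be the rotation by $\pi/2$, and write $\sigma=a+bJ$ with $a$ symmetric. We call $\sigma$ \emph{regular} if it is smooth on $\cD$ and $a$ is positive definite on $\cD$. In this case~\eqref{eq:form} is called a \emph{regular form}. The following standard steps explain why little is lost by studying~\eqref{eq:pde} for a special class of coefficients. Only the last one is used in the proofs.

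\emph{Step 1.} Let $L_0=\sum a_{ij}\partial_{ij}+\sum d_i\partial_i$ be a smooth, uniformly elliptic operator on $\cD$, and let $m>0$ solve the adjoint equation. Then $mL_0u=\nabla\cdot(ma\nabla u)+X\cdot\nabla u$ with $\nabla\cdot X=0$. Writing $X=-J\nabla b$, we obtain~\eqref{eq:pde} with $\sigma=ma+bJ$.

\emph{Step 2.} The derivative of $u$ along any smooth inward field transversal to $\T$ equals $c_1Kf+c_2f'$, with smooth functions $c_1>0$ and $c_2$. Thus the choice of the boundary derivative affects only the scale and the first-order term.

\emph{Step 3.} For an orientation-preserving diffeomorphism $\Theta$ of $\cD$, the coefficient
\begin{equation}\label{eq:push}
 \Theta_*\sigma=\frac{D\Theta\,\sigma\,(D\Theta)^{\mathsf T}}{\det D\Theta}\circ\Theta^{-1}
\end{equation}
has the form $\E(f\circ\Theta,g\circ\Theta)$. One can choose $\Theta$, equal to the identity on $\T$, so that linear functions become solutions (Lemma~\ref{lem:coord}). These \emph{harmonic coordinates} take the place of the natural scale used in~\cite{K}.

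\subsection{Assumptions and main result}

We keep the normalisation of Step~3 and give up smoothness and strict ellipticity.

\begin{definition}\label{def:L}
An operator of class $\ops$ is a pair $L=(\sigma,\alpha)$, where $\alpha$ is a finite non-negative measure on $\T$, and $\sigma(dz)=a(dz)+b(z)J\,dz$ satisfies:
\begin{enumerate}
\item $a$ is a finite measure on $\D$ with values in symmetric non-negative definite matrices;
\item $b$ is an integrable real function on $\D$;
\item $\nabla\cdot(\sigma\xi)=0$ in $\D$, in the sense of distributions, for every $\xi\in\R^2$.
\end{enumerate}
\end{definition}

The measure $\alpha$ is a conducting layer on the boundary, like the atom at $0$ allowed in~\cite{K}. For a Lipschitz function $u$ on $\cD$, an \emph{approximating sequence} consists of smooth functions $u_j$ that converge to $u$ uniformly and have uniformly bounded gradients. The measures $\sigma\nabla u_j$ converge weakly to a limit which depends only on $u$ (Lemma~\ref{lem:flux}). We denote it by $\sigma\nabla u$.

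\begin{definition}
A function $u$ is \emph{harmonic} for $L$ if it is Lipschitz on $\cD$ and $\nabla\cdot(\sigma\nabla u)=0$ in $\D$.
\end{definition}

\begin{proposition}\label{prop:ext}
Let $L$ be of class $\ops$ and $f,g\in C^\infty(\T)$. There is a harmonic function $u$ with boundary values $f$. The number
\begin{equation}\label{eq:dn}
 \E_L(f,g)=\int_\D\nabla G\cdot\sigma\nabla u+\int_\T f'g'\,d\alpha
\end{equation}
depends neither on the choice of $u$ nor on the smooth extension $G$ of $g$.
\end{proposition}

We call $\E_L$ the \emph{Dirichlet-to-Neumann form} of $L$. It determines the operator $K$, with values in distributions, by~\eqref{eq:form}.

We turn to the boundary. Identify $\T$ with $\R/2\pi\mathbb Z$, and let $d(x,y)$ be the length of the chord from $x$ to $y$. Let $\nu$ be a non-negative Radon measure on $\T^2$ with the diagonal removed. We say that $\nu$ is \emph{totally positive} if
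\begin{equation}\label{eq:tp}
 \det\bigl(\nu(I_i\times I_j')\bigr)_{i,j=1}^m\ge0
\end{equation}
for all $m$ and all disjoint closed arcs $I_1,\dots,I_m,I_m',\dots,I_1'$ in this cyclic order. Equivalently, the signed measure $\det(\nu(dx_i,dy_j))$ is non-negative on every such product of arcs. So we may replace the indicators of the arcs in~\eqref{eq:tp} by non-negative smooth, or bounded Borel, functions supported in them. For a continuous density the condition is~\eqref{eq:tp0}.

For $y=x+s$ with $0<s<2\pi$, put
\[
 \Phi_{f,g}(x,y)=\int_x^{x+s}(g(t)-g(x))f'(t)\,dt-\omega(s)\int_\T gf',\qquad \omega(s)=\frac{s-\sin s}{2\pi}.
\]
This is the jump term $-g(x)(f(y)-f(x))$, compensated by a drift so that it vanishes for $g=1$.

\begin{definition}\label{def:K}
A bilinear form $\E$ on $C^\infty(\T)$ is of class $\dns$ if
\begin{equation}\label{eq:K}
 \E(f,g)=\int_\T f'g'\,d\alpha+\beta\int_\T gf'+\iint\Phi_{f,g}\,d\nu ,
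\end{equation}
where $\alpha$ is a finite non-negative measure, $\beta\in\R$, $\iint d(x,y)^2\,\nu(dx,dy)<\infty$, and $\nu$ is totally positive.
\end{definition}

Limits of forms are always pointwise limits on $C^\infty(\T)\times C^\infty(\T)$.

\begin{theorem}\label{thm:main}
For a bilinear form $\E$ on $C^\infty(\T)$ the following are equivalent:
\begin{enumerate}
\item\label{it:a} $\E$ is the Dirichlet-to-Neumann form of an operator of class $\ops$;
\item\label{it:b} $\E$ is the limit of a sequence of regular forms;
\item\label{it:c} $\E$ is of class $\dns$.
\end{enumerate}
\end{theorem}

The equivalence of~\ref{it:b} and~\ref{it:c} is proved in Section~\ref{sec:approx}, using a discrete result stated in Section~\ref{sec:discrete}. Proposition~\ref{prop:ext} and the equivalence of~\ref{it:a} and~\ref{it:b} are proved in Section~\ref{sec:ext}.

In Section~\ref{sec:ex} we show that the translation-invariant members of $\dns$ are exactly the operators of~\cite{K}. We also show that the other half of the theorem in~\cite{K}, uniqueness of the coefficients, is false in the present generality, and that degenerate coefficients cannot be avoided in~\ref{it:a}. We do not determine which forms of class $\dns$ come from uniformly elliptic coefficients.

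\subsection{Variants}

A direct calculation gives
\begin{equation}\label{eq:Phi}
 \Phi_{f,g}(x,y)+\Phi_{f,g}(y,x)=\Phi_{f,g}(x,y)+\Phi_{g,f}(x,y)=(f(y)-f(x))(g(y)-g(x)),
\end{equation}
while~\eqref{eq:K} implies
\begin{equation}\label{eq:offdiag}
 \E(f,g)=-\iint g(x)f(y)\,\nu(dx,dy)\quad\text{if $f$ and $g$ have disjoint supports.}
\end{equation}
Hence~\eqref{eq:K} is symmetric if and only if $\nu$ is symmetric and $\beta=0$. In that case its last term is $\frac12\iint(f(y)-f(x))(g(y)-g(x))\,d\nu$.

\begin{theorem}\label{thm:sym}
For a bilinear form $\E$ on $C^\infty(\T)$ the following are equivalent:
\begin{enumerate}
\item $\E=\E_L$ for an operator $L$ of class $\ops$ with $b=0$;
\item $\E$ is the limit of a sequence of forms~\eqref{eq:form} with smooth positive scalar conductivities $\sigma$;
\item $\E$ is symmetric and of class $\dns$.
\end{enumerate}
\end{theorem}

Thus the condition of Ingerman and Morrow, with non-strict inequalities, is sufficient up to closure. When $b=0$, Definition~\ref{def:L} says that $a$ is the cofactor matrix of the Hessian of a convex function. So every such form is realised exactly by a linearised Monge--Amp\`ere equation, together with a boundary layer.

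Forms of class $\dns$ satisfy $\E(f,1)=0$. This is only a normalisation of the first-order term, as the next result shows. A linear map $K\colon C^\infty(\T)\to C(\T)$ is called a \emph{L\'evy-type operator} if $Kf(x)\le0$ whenever $f$ attains its maximum at $x$; in particular $K1=0$. Its jump kernel is the measure $\nu$ determined by~\eqref{eq:offdiag}, with $\E(f,g)=-\int gKf$.

\begin{corollary}\label{cor:op}
The jump kernel of a L\'evy-type operator $K$ is totally positive if and only if there are an operator $L$ of class $\ops$ and a distribution $\tau$ on $\T$ such that $-\int gKf=\E_L(f,g)+\langle\tau,gf'\rangle$ for all $f,g\in C^\infty(\T)$.
\end{corollary}

This follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:courrege}.

\subsection{Notation and preliminaries}

The letters $F,G$ denote smooth extensions of $f,g$ to $\cD$, and $C$ denotes constants. The standard basis vectors of $\R^n$ are $\delta_1,\dots,\delta_n$. We write $q^{\ac}$ for the density of the absolutely continuous part of a measure $q$. We fix cut-off functions $\chi_\delta\in C_c^\infty(\D)$ with $0\le\chi_\delta\le1$, $\chi_\delta(z)=1$ for $|z|\le1-\delta$, and $|\nabla\chi_\delta|\le C/\delta$. If $u$ is Lipschitz and vanishes on $\T$, then $u\nabla\chi_\delta$ tends to zero boundedly at every point of $\cD$ as $\delta\to0$.

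\section{Auxiliary discrete problem}\label{sec:discrete}

Let $n\ge3$, and take indices modulo $n$. Two sequences $P=(p_1,\dots,p_m)$ and $Q=(q_1,\dots,q_m)$ form a \emph{circular pair} if $p_1,\dots,p_m,q_m,\dots,q_1$ are distinct and in cyclic order. For an $n\times n$ matrix $K$, the determinant of $K_{PQ}=(K_{p_iq_j})$ is then a \emph{circular minor}. Let $\Omega$ be the set of real $n\times n$ matrices with zero row sums, zero column sums and non-negative circular minors. Let $\Omega^+\subset\Omega$ consist of those whose circular minors are all positive.

Circular minors do not involve diagonal entries. An entry $K_{j,j\pm1}$ can occur in $K_{PQ}$ only in position $(1,1)$ or $(m,m)$, where its cofactor is a smaller circular minor, or $1$. Therefore
\begin{equation}\label{eq:edge}
 \text{increasing an entry $K_{j,j\pm1}$ preserves non-negativity of all circular minors.}
\end{equation}

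The next theorem realises a matrix by a first-order system in the disc. Divide $\T$ into consecutive closed arcs $A_1,\dots,A_{2n}$.

\begin{theorem}\label{thm:discrete}
\begin{enumerate}
\item\label{it:dense} The set $\Omega^+$ is dense in $\Omega$. The same holds for the subsets of symmetric matrices.
\item\label{it:fill} Let $K\in\Omega^+$. There are Lipschitz functions $u_h,v_h$ on $\cD$, depending linearly on $h\in\R^n$, and a measurable field $T$ of $2\times2$ matrices of norm at most $1$, independent of $h$, with the following properties. On $A_{2j-1}$ we have $u_h=h_j$, and the total increment of $v_h$ is $-(Kh)_j$. On $A_{2j}$ the function $v_h$ is constant. The fields $p=\nabla u_h$ and $q=-J\nabla v_h$ satisfy
\begin{equation}\label{eq:T}
 p-q=T(p+q)\quad\text{almost everywhere.}
\end{equation}
If $K$ is symmetric, then $T$ can be chosen symmetric.
\end{enumerate}
\end{theorem}

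Note that~\eqref{eq:T} implies $p\cdot q\ge0$, and that $p\cdot q$ is the Jacobian of $(u_h,v_h)$. The proof is in Appendix~\ref{app}.

\section{Approximation by regular forms}\label{sec:approx}

We first show that limits of regular forms are of class $\dns$.

\begin{lemma}\label{lem:closed}
The class $\dns$ is closed in the topology of pointwise convergence, and this topology is metrisable on $\dns$.
\end{lemma}

\begin{proof}
We have $\omega(s)=O(s^3)$ and $\omega(2\pi-s)=1-\omega(s)$. Hence $\Psi_{f,g}=2\Phi_{f,g}/d^2$ extends continuously to $\T^2$, equals $f'g'$ on the diagonal, and is bounded by $C\|f\|_{C^1}\|g\|_{C^1}$. Let $\mu$ be the measure equal to $\alpha$ on the diagonal and to $\frac12d^2\nu$ off it. Then~\eqref{eq:K} reads
\[
 \E(f,g)=\beta\int gf'+\iint\Psi_{f,g}\,d\mu .
\]
By~\eqref{eq:Phi}, $\mu(\T^2)=\E(\cos,\cos)+\E(\sin,\sin)$, and then $\E(\sin,\cos)$ controls $\beta$. By weak compactness of measures, a limit of such forms has the same representation. Total positivity passes to the limit by~\eqref{eq:offdiag}. Finally, $|\E(f,g)|\le C_\E\|f\|_{C^1}\|g\|_{C^1}$, with $C_\E$ controlled by the three values above. So the topology on $\dns$ is determined by the values on trigonometric monomials.
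\end{proof}

\begin{lemma}\label{lem:courrege}
For a L\'evy-type operator $K$, the form $-\int gKf$ equals $\int f'g'\,d\alpha+\iint\Phi_{f,g}\,d\nu+\langle\tau,gf'\rangle$. Here $\alpha$ is finite and non-negative, $\iint d^2\,d\nu<\infty$, and $\tau$ is a distribution. If $\int Kf=0$ for all $f$, then $\tau$ is constant.
\end{lemma}

\begin{proof}
By Courr\`ege's theorem~\cite{BCP},
\[
 Kf(x)=\alpha(x)f''(x)+c(x)f'(x)+\int\bigl(f(y)-f(x)-f'(x)\sin(y-x)\bigr)\nu(x,dy),
\]
where $\alpha\ge0$, $c$ and $\int d(x,y)^2\nu(x,dy)$ are bounded Borel functions. Put $h=gf'$. Then $-gf''=f'g'-h'$, and
\[
 -g(x)\bigl(f(y)-f(x)-f'(x)\sin s\bigr)=\Phi_{f,g}(x,y)-\Bigl(\int_x^{x+s}h-\omega(s)\int_\T h-h(x)\sin s\Bigr).
\]
The last bracket is linear in $h$ and bounded by $Cd(x,y)^2\|h\|_{C^1}$. Integration gives the first claim. For the second, take $g=1$ to get $\langle\tau,f'\rangle=0$ for all $f$.
\end{proof}

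\begin{lemma}\label{lem:regular}
Every regular form is of class $\dns$.
\end{lemma}

\begin{proof}
By the maximum principle $K$ is a L\'evy-type operator, and $\int Kf=0$. By Lemma~\ref{lem:courrege}, only total positivity remains. We use the alternation argument of~\cite{IM}. Let $g_i,f_j\ge0$ be smooth and supported in arcs $I_i,I_j'$ as in~\eqref{eq:tp}, and let $M_{ij}=\int g_iKf_j$. We prove $\det M\ge0$ by induction on $m$, and we may assume $\det M\ne0$.

Suppose that $(-1)^i(Mc)_i>0$ for all $i$. Put $f=\sum c_jf_j$, and let $u$ be the solution with boundary values $f$. There are $x_i\in I_i$ with $(-1)^iKf(x_i)>0$. Since $f=0$ near $x_i$, we have $(-1)^iu>0$ on a short inward normal segment at $x_i$. By the maximum principle, this segment continues inside $\{(-1)^iu>0\}$ to a point $y_i\in\T$ with $(-1)^if(y_i)>0$. Consecutive paths are disjoint, so $x_i,x_{i+1},y_{i+1},y_i$ are in cyclic order. Also, $y_i$ and $y_{i+1}$ lie in different arcs $I_j'$. Hence $y_i\in I_i'$, and $(-1)^ic_i>0$ for all $i$.

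By continuity, $(-1)^{i+j}(M^{-1})_{ji}\ge0$ for all $i,j$. This says that every non-zero minor of $M$ of order $m-1$ has the sign of $\det M$. There is such a minor, and it is positive by induction (for $m=1$ it equals $1$).
\end{proof}

Let $\mathcal R$ be the closure of the set of regular forms. We have shown that $\mathcal R\subset\dns$. For the converse we use \emph{discrete forms}
\begin{equation}\label{eq:discrete}
 \E(f,g)=-\sum_{i,j=1}^nK_{ij}\,g(\theta_i)f(\theta_j),\qquad K\in\Omega,
\end{equation}
where $\theta_1,\dots,\theta_n\in\T$ are in cyclic order.

\begin{lemma}\label{lem:discretise}
Every form of class $\dns$ is in the closure of the set of discrete forms. Every symmetric one is in the closure of the set of symmetric discrete forms.
\end{lemma}

\begin{proof}
We first reduce to finitely supported $\nu$. Fix $\delta\in(0,1)$, and let $\ell=2\pi/n$, $\theta_j=\theta_0+j\ell$, $I_j=[\theta_j,\theta_j+(1-\delta)\ell]$ and $E=\bigcup I_j$. Averaging over $\theta_0$ shows that $\theta_0$ can be chosen so that the complement of $E\times E$ carries at most a fraction $2\delta$ of the finite measure $d^2\nu$. Let $\nu_n$ have mass $\nu(I_i\times I_j)$ at $(\theta_i,\theta_j)$ for $i\ne j$. It is totally positive. If $\pi_n$ maps $I_j$ to $\theta_j$, then
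\[
 \iint\Phi_{f,g}\,d\nu_n=\iint_{E\times E}\Phi_{f,g}(\pi_nx,\pi_ny)\,\nu(dx,dy),
\]
with $\Phi_{f,g}=0$ on the diagonal. The gaps between the arcs give $d(\pi_nx,\pi_ny)\le C\delta^{-1}d(x,y)$ on $E\times E$. By dominated convergence,
\[
 \limsup_{n\to\infty}\Bigl|\iint\Phi_{f,g}\,d\nu_n-\iint\Phi_{f,g}\,d\nu\Bigr|\le C_{f,g}\,\delta .
\]
As $\delta$ is arbitrary, we may assume that $\nu$ is finitely supported. Then
\[
 \E(f,g)=\int f'g'\,d\alpha+\int c\,gf'-\iint g(x)(f(y)-f(x))\,d\nu
\]
for a step function $c$. In the symmetric case $c=0$.

Now take a partition $\theta_1,\dots,\theta_n$ containing the coordinates of all atoms of $\nu$. On $[\theta_j,\theta_{j+1})$, let $\ell_j$ be the length, $\alpha_j$ the mass of $\alpha$, and $c_j$ the value of $c$. Write $\Delta_jf=f(\theta_{j+1})-f(\theta_j)$. Replace the first two terms of $\E$ by
\[
 \sum_j\Bigl(\frac{\alpha_j}{\ell_j^2}+\frac{|c_j|}2\Bigr)\Delta_jf\,\Delta_jg+\sum_jc_j\,\frac{g(\theta_j)+g(\theta_{j+1})}2\,\Delta_jf .
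\]
The new form converges to $\E$ as the mesh tends to zero. It still vanishes for $f=1$ and for $g=1$. Off the diagonal, its matrix is the matrix of $\nu$ with $\alpha_j/\ell_j^2+(|c_j|\mp c_j)/2\ge0$ added to the entries $(j,j+1)$ and $(j+1,j)$. By~\eqref{eq:edge} it belongs to $\Omega$. Both steps preserve symmetry.
\end{proof}

\begin{lemma}\label{lem:smooth}
Every discrete form belongs to $\mathcal R$. Every symmetric one is a limit of regular forms with symmetric $\sigma$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:discrete}\ref{it:dense} we may assume $K\in\Omega^+$. Let $\phi\colon\T\to\T$ be a smooth non-decreasing map of degree one which sends $A_{2j-1}$ to $\theta_j$. Given $f$, take the functions of Theorem~\ref{thm:discrete}\ref{it:fill} with $h_j=f(\theta_j)$, and rescale them to the disc $|z|\le\frac12$. Extend them to $\cD$ so that $v$ is constant along radii, and $u$ is affine along radii and equal to $f\circ\phi$ on $\T$. Call the result $u_f,v_f$, and put $p_f=\nabla u_f$, $q_f=-J\nabla v_f$.

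In the outer annulus, $p_f=0$ in the sectors over the arcs $A_{2j-1}$, and $q_f=0$ in the other sectors. So~\eqref{eq:T} holds there with $T=-I$ and $T=I$, respectively. Moreover $\nabla\cdot q_f=0$, and
\[
 \int_\D q_f\cdot p_g=\int_\T(g\circ\phi)\,dv_f=\E(f,g).
\]

Put $T_\eps=(1-\eps)T$ and $\sigma_\eps=(I+T_\eps)^{-1}(I-T_\eps)$. The relation $q=\sigma_\eps p$ is equivalent to $p-q=T_\eps(p+q)$. Hence $\sigma_\eps$ is bounded and uniformly elliptic, and it is symmetric if $T$ is. Let $u_\eps\in H^1(\D)$ solve~\eqref{eq:pde} for $\sigma_\eps$, with boundary values $f\circ\phi$. Put $p_\eps=\nabla u_\eps$, $q_\eps=\sigma_\eps p_\eps$ and $\E_\eps(f,g)=\int q_\eps\cdot p_g$.

We claim that $\E_\eps\in\mathcal R$. Mollifications of $\sigma_\eps$ converge almost everywhere with uniform ellipticity bounds, so their solutions converge in $H^1$. For each regular coefficient, we may approximate $\phi$ in $C^1$ by diffeomorphisms of $\T$, extend these to $\cD$, and apply~\eqref{eq:push}. This proves the claim, and it preserves symmetry of the coefficient.

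It remains to show that $\E_\eps\to\E$. Let $\tilde p_\eps=p_\eps-p_f$ and $\tilde q_\eps=q_\eps-q_f$. The first field is the gradient of a function in $H_0^1$, and the second is divergence-free. So they are orthogonal in $L^2$, and $\|\tilde p_\eps-\tilde q_\eps\|=\|\tilde p_\eps+\tilde q_\eps\|$. On the other hand,
\[
 \tilde p_\eps-\tilde q_\eps=(1-\eps)T(\tilde p_\eps+\tilde q_\eps)-\eps T(p_f+q_f).
\]
Therefore $\|\tilde p_\eps\pm\tilde q_\eps\|\le\|p_f+q_f\|$. Any weak limit point $(p,q)$ of $(\tilde p_\eps,\tilde q_\eps)$ as $\eps\to0$ satisfies~\eqref{eq:T}, with $p\in\nabla H_0^1$ and $\nabla\cdot q=0$. Hence, for every real $t$,
\[
 0\le\int(p_g+tp)\cdot(q_g+tq)=\E(g,g)+t\int q\cdot p_g .
\]
Thus $\int q\cdot p_g=0$, which means that $\E_\eps(f,g)\to\E(f,g)$.
\end{proof}

We conclude that $\mathcal R=\dns$. By metrisability, conditions~\ref{it:b} and~\ref{it:c} of Theorem~\ref{thm:main} are equivalent.

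\section{Harmonic extensions}\label{sec:ext}

We begin with the meaning of $\sigma\nabla u$. Let $u$ be Lipschitz, with an approximating sequence $u_j$. Let $\mu$ be a finite measure on $\D$ with respect to which Lebesgue measure and the other measures under consideration are absolutely continuous. A subsequence of $\nabla u_j$ converges weakly-$*$ in $L^\infty(\mu)$ to some $p$, and $p=\nabla u$ Lebesgue almost everywhere.

\begin{lemma}\label{lem:flux}
\begin{enumerate}
\item\label{it:pair} If $q$ is a finite divergence-free vector measure on $\D$, then $\nabla\cdot(uq)=p\cdot q$. The absolutely continuous part of this measure is $\nabla u\cdot q^{\ac}$. If $u=0$ on $\T$, then $\int p\cdot dq=0$.
\item For $\sigma$ as in Definition~\ref{def:L}, $\sigma\nabla u_j$ converges weakly to $\sigma\nabla u=\sigma p$, and
\begin{equation}\label{eq:flux}
 \xi\cdot\sigma\nabla u=\nabla\cdot(u\,\sigma\xi)+2b\,\xi\cdot J\nabla u\qquad(\xi\in\R^2).
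\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to the limit in $\nabla\cdot(u_jq)=\nabla u_j\cdot q$. If $u=0$ on $\T$, then $\int\chi_\delta\,p\cdot dq=-\int u\nabla\chi_\delta\cdot dq\to0$. For the second part, use $\sigma=\sigma^{\mathsf T}+2bJ$ and apply the first part to $q=\sigma\xi$. This gives~\eqref{eq:flux} for $\sigma p$, so the limit does not depend on any choices.
\end{proof}

Call a regular coefficient \emph{normalised} if $\nabla\cdot(\sigma\xi)=0$ for all $\xi\in\R^2$. The next two lemmas give bounds which do not involve ellipticity constants.

\begin{lemma}\label{lem:coord}
Every regular form comes from a normalised coefficient, which is symmetric if the original one is. For a normalised coefficient, the solution with boundary values $f$ satisfies $\sup|\nabla u|\le C\|f\|_{C^2}$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the pair of solutions equal to $z_1$ and $z_2$ on $\T$. We recall the Rad\'o--Kneser--Choquet argument; see~\cite{AN}. For $\xi\ne0$, the solution $\xi\cdot\Theta$ has no critical point in $\D$. Otherwise, by the Hartman--Wintner theorem and the maximum principle, its boundary values would cross some level four times. It has no critical point on $\T$ either, by Hopf's lemma at its two extrema. So $\Theta$ is a local diffeomorphism of $\cD$ fixing $\T$, hence a diffeomorphism. The coefficient $\Theta_*\sigma$ is normalised and has the same form.

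For normalised $\sigma$, equation~\eqref{eq:pde} reads $\sum a_{ij}\partial_{ij}u=0$. By~\cite[Lemma~12.6]{GT}, a solution of such an equation in a convex planar domain has gradient bounded by the largest slope of an affine function that agrees with $f$ at three boundary points. This slope is at most $C\|f\|_{C^2}$. Indeed, if it were larger, the difference of the two functions would have only two critical points on $\T$, contrary to Rolle's theorem.
\end{proof}

\begin{lemma}\label{lem:korn}
For a normalised coefficient, $\int_\D|\sigma|\le C|\int_\D\sigma|$. Moreover, $\|b\|_{L^2(E)}\le C_E|\int_\D\sigma|$ for every compact $E\subset\D$.
\end{lemma}

\begin{proof}
The normalisation means that $J\sigma^{\mathsf T}J^{\mathsf T}=JaJ^{\mathsf T}-bJ$ is the derivative of a smooth map $w\colon\cD\to\R^2$. Let $B$ be a disc of radius $r$ with $2B\subset\D$, and put $A(B)=\int_{2B}\tr a$. We use the $L^1$ Poincar\'e inequality for the symmetric gradient~\cite[Chapter~II]{T}. It gives $w_B\in\R^2$ and $b_B\in\R$ such that $\tilde w(z)=w(z)-w_B+b_BJz$ satisfies $\int_{2B}|\tilde w|\le CrA(B)$.

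The map $\tilde w$ is strictly monotone: $(\tilde w(z')-\tilde w(z))\cdot(z'-z)>0$ for $z'\ne z$. So $|\tilde w(z')|\ge\frac12|\tilde w(z)|$ whenever $z'-z$ makes an angle at most $\pi/3$ with $\tilde w(z)$. Averaging over such $z'$ gives $\sup_B|\tilde w|\le CA(B)/r$. Since $\tilde w$ is injective and $\det D\tilde w=\det a+(b-b_B)^2$, we get
\begin{equation}\label{eq:local}
 \int_B(b-b_B)^2\le|\tilde w(B)|\le\frac{CA(B)^2}{r^2},\qquad\text{and so}\qquad\int_B|b-b_B|\le CA(B).
\end{equation}

Take a Whitney family of discs $B$, each with centre $z$ and radius $(1-|z|)/4$, such that the discs $\frac12B$ cover $\D$ and the discs $2B$ have bounded overlap. Fix $B_0$ with $0\in\frac12B_0$. Join each $B'$ to $B_0$ by a chain of distinct discs whose halves intersect successively and meet the segment from $0$ to the centre of $B'$. By~\eqref{eq:local}, neighbours in a chain satisfy $|b_{B_1}-b_{B_2}|\le C(A(B_1)+A(B_2))/|B_1|$. A disc $B$ occurs in the chain of $B'$ only if $B'\subset CB$, and such discs $B'$ have total area at most $C|B|$. Summing over $B'$, we obtain
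\[
 \int_\D|b-b_{B_0}|\le C\sum_BA(B)\le C\int_\D\tr a .
\]
Hence $\int|b|\le C(|\int b|+\int\tr a)$, which gives the first claim. The second follows from the first and~\eqref{eq:local}.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\sigma_n$ be normalised coefficients, with forms $\E_n$, such that $\int_\D\sigma_n$ is bounded. There are a subsequence and an operator $(\sigma,\alpha)$ of class $\ops$ such that $\sigma_n\to\sigma$ vaguely in $\D$ and the following holds. Every $f\in C^\infty(\T)$ has a harmonic extension $u_f$ with
\[
 \lim\E_n(f,g)=\int_\D\nabla G\cdot\sigma\nabla u_f+\int_\T f'g'\,d\alpha\qquad(g\in C^\infty(\T)).
\]
If the measures $|\sigma_n|\,dz$ are tight in $\D$, then $\alpha=0$.
\end{lemma}

\begin{proof}
Let $u_{n,f}$ be the solutions for $\sigma_n$, and put $q_{n,f}=\sigma_n\nabla u_{n,f}\,dz$. By Lemmas~\ref{lem:coord} and~\ref{lem:korn} and a diagonal argument, we may assume the following. The coefficients $\sigma_n$ converge vaguely in $\D$ to some $\sigma$ as in Definition~\ref{def:L}, and $|\sigma_n|\,dz\to\rho$ weakly on $\cD$. For every $f$, $u_{n,f}\to u_f$ uniformly and $q_{n,f}\to q_f$ weakly on $\cD$.

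The limits are linear in $f$, the function $u_f$ is Lipschitz, and $|q_f|\le C\|f\|_{C^2}\rho$. Also, $q_f$ is divergence-free in $\D$, and
\begin{equation}\label{eq:lim}
 \lim\E_n(f,g)=\int_{\cD}\nabla G\cdot dq_f .
\end{equation}
For smooth $\ph\ge0$ on $\cD$, the equation for $u_{n,f}$ gives
\[
 0\le\int\ph\,\nabla u_{n,f}\cdot dq_{n,f}=\int\nabla(\ph F)\cdot dq_{n,f}-\int u_{n,f}\nabla\ph\cdot dq_{n,f}.
\]
In the limit,
\begin{equation}\label{eq:minty}
 0\le\int_{\cD}\nabla(\ph F)\cdot dq_f-\int_{\cD}u_f\nabla\ph\cdot dq_f .
\end{equation}

\emph{The interior.} For $\ph$ supported in $\D$, inequality~\eqref{eq:minty} says that $\nabla\cdot(u_fq_f)\ge0$. By Lemma~\ref{lem:flux}\ref{it:pair}, $\nabla u_f\cdot q_f^{\ac}\ge0$ almost everywhere. For $f(z)=\xi\cdot z$ we have $u_f=\xi\cdot z$ and $q_f=\sigma\xi$ in $\D$. By linearity, at almost every point,
\[
 (\nabla u_f-\xi)\cdot(q_f^{\ac}-\sigma^{\ac}\xi)\ge0
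\]
for all rational $\xi$, and hence for all $\xi$. Taking $\xi=\nabla u_f-t\eta$ and letting $t\to0^\pm$, we find that $q_f^{\ac}=\sigma^{\ac}\nabla u_f$.

Next, apply~\eqref{eq:flux} to $\sigma_n$ and $u_{n,f}$. The first term on the right converges to $\nabla\cdot(u_f\sigma\xi)$, and the second is locally bounded in $L^2$ by Lemma~\ref{lem:korn}. So $q_f-\sigma\nabla u_f$ is absolutely continuous in $\D$. We have just shown that its density is zero. Thus $q_f=\sigma\nabla u_f$ in $\D$, and $u_f$ is harmonic.

\emph{The boundary.} If $G=0$ on $\T$, then~\eqref{eq:lim} vanishes, and so does $\int_\D\nabla G\cdot dq_f$ by Lemma~\ref{lem:flux}\ref{it:pair}. Hence the restriction of $q_f$ to $\T$ is tangential. Let $k_f$ be its density with respect to $\rho$, so that $\T$ contributes $\int_\T g'k_f\,d\rho$ to~\eqref{eq:lim}.

Take $\ph=\psi(1-\chi_\delta)$ in~\eqref{eq:minty}, with smooth $\psi\ge0$. As $\delta\to0$, the function $(F-u_f)\nabla\ph$ tends to zero boundedly at every point. We obtain $\int_\T\psi f'k_f\,d\rho\ge0$, that is, $f'k_f\ge0$ almost everywhere for $\rho$.

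Choose the densities linearly in $f$ on trigonometric polynomials, and use the polynomials with rational coefficients to fix a common null set. For $\rho$-almost every $x\in\T$, the linear functionals $f\mapsto f'(x)$ and $f\mapsto k_f(x)$ then have a non-negative product. Therefore $k_f(x)=\lambda(x)f'(x)$ with $\lambda(x)\ge0$. The bound $|k_f|\le C\|f\|_{C^2}$ shows that $\lambda$ is bounded and extends this identity to all smooth $f$. It remains to put $\alpha=\lambda\rho$ on $\T$. Tightness implies $\rho(\T)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
Let $\eta_n$ be a mollifier supported in the disc of radius $1/n$, and put
\begin{equation}\label{eq:moll}
 \sigma_n(z)=(\sigma*\eta_n)\bigl((1-\tfrac2n)z\bigr)+\tfrac1nI .
\end{equation}
These coefficients are normalised and converge vaguely to $\sigma$. The measures $|\sigma_n|\,dz$ are bounded and tight. Lemma~\ref{lem:compact} therefore provides harmonic extensions.

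Independence of $G$ follows from Lemma~\ref{lem:flux}\ref{it:pair}. If $u$ is harmonic with boundary values $g$, the same lemma applied to $u-G$ gives
\begin{equation}\label{eq:energy}
 \int\nabla G\cdot\sigma\nabla u=\int p\cdot\sigma p\ge0 .
\end{equation}
Now let $u_0$ be harmonic and zero on $\T$. Applying~\eqref{eq:energy} to $u+tu_0$ for all real $t$, we get $\int\nabla G\cdot\sigma\nabla u_0=0$. As $g$ is arbitrary, \eqref{eq:dn} does not depend on the choice of the harmonic extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=(\sigma,\alpha)$. By Lemma~\ref{lem:compact}, the form of $(\sigma,0)$ is a limit of the regular forms given by~\eqref{eq:moll}, so it is of class $\dns$. Adding $\int f'g'\,d\alpha$ preserves this class. Thus~\ref{it:a} implies~\ref{it:c}, which is equivalent to~\ref{it:b}.

Suppose that regular forms $\E_n$ converge to $\E$. By Lemma~\ref{lem:coord} their coefficients $\sigma_n$ can be taken normalised. The entries of $\int_\D\sigma_n$ are the numbers $\E_n(z_j,z_i)$, so they are bounded. Lemma~\ref{lem:compact} now gives~\ref{it:a}.
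\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
If $b=0$, the coefficients~\eqref{eq:moll} are symmetric, and so is $\E_L$. Hence each of (a) and (b) implies (c). Assume (c). By Lemmas~\ref{lem:closed}, \ref{lem:discretise} and~\ref{lem:smooth}, $\E$ is the limit of a sequence of regular forms with symmetric coefficients. The previous proof then gives (a).

By a theorem of Marino and Spagnolo~\cite{MS}, every bounded, uniformly elliptic symmetric coefficient is a $G$-limit of scalar ones, uniformly bounded above and below. Under $G$-convergence the fluxes of solutions with fixed boundary values converge weakly, so the forms~\eqref{eq:form} converge. Mollifying the scalar coefficients gives (b).
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Translation-invariant operators}

Identify $\T$ with $\R\cup\{\infty\}$ by $\theta\mapsto\tan(\theta/2)$. For $f\in C^\infty(\T)$, the function $f_0=f-f(\infty)$ and all its derivatives are in $L^2(\R)$. Consider a L\'evy operator on $\R$,
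\[
 Kf(x)=\alpha_0f''(x)+\beta_0f'(x)-\gamma f(x)+\int\bigl(f(x+s)-f(x)-sf'(x)\mathbf 1_{|s|<1}\bigr)\mu(ds),
\]
with $\alpha_0,\gamma\ge0$, $\beta_0\in\R$ and a L\'evy measure $\mu$. Put $\E(f,g)=-\int_\R g_0Kf_0\,dx$.

\begin{proposition}\label{prop:cm}
The form $\E$ is of class $\dns$ if and only if $\mu$ has a density which is a completely monotone function of $|s|$ on each half-line.
\end{proposition}

\begin{proof}
We first check that $\E$ is given by~\eqref{eq:K}, with
\[
 \nu(dx,dy)=dx\,\mu(dy-x)+\gamma\,dx\,\delta_\infty(dy)+\gamma\,\delta_\infty(dx)\,dy .
\]
The local terms are clear, and by~\eqref{eq:Phi} the part of $\nu$ involving $\gamma$ contributes $\gamma\int f_0g_0$. For fixed $s$, Fubini's theorem gives
\begin{align*}
 -\int g_0(x)(f(x+s)-f(x))\,dx&=\int\!\!\int_x^{x+s}(g(t)-g(x))f'(t)\,dt\,dx-s\int gf'\\
 &=\int\Phi_{f,g}(x,x+s)\,dx+c(s)\int gf'
\end{align*}
for some constant $c(s)$. Integrate against $\mu$. Taking $f=g=\cos\theta$ and $f=g=\sin\theta$ shows that $\iint d^2\,d\nu<\infty$. It follows that $c(s)+s\mathbf 1_{|s|<1}$ is $\mu$-integrable, and we get~\eqref{eq:K}.

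Suppose that $\nu$ is totally positive. Let $h_j\ge0$ be smooth and supported in disjoint intervals of $(0,\infty)$. Testing with $g_i(x)=h_i(-x)$ and $f_j=h_j$ shows that the symmetric matrix $(\int h_i*h_j\,d\mu)$ has non-negative principal minors. By density in $L^2$, $\int h*h\,d\mu\ge0$ for all real $h\in C_c^\infty((0,\infty))$. So $\ph(t)=\int(h*h)(s-t)\,\mu(ds)$ is bounded and continuous on $[0,\infty)$, and all matrices $(\ph(t_i+t_j))$ are non-negative definite. By the Bernstein--Widder theorem~\cite[Chapter~VI]{W}, $\ph$ is completely monotone. Letting $h$ approach the Dirac mass at $0$ proves the claim on $(0,\infty)$. The other half-line is treated in the same way.

Conversely, let the density of $\mu$ be $\int e^{-rs}\mu_\pm(dr)$ for $\pm s>0$, where $\mu_\pm\ge0$ is carried by $\{\pm r>0\}$. In~\eqref{eq:tp}, after transposing if necessary, we may assume that the arcs $I_i$ lie in a bounded interval $A$ disjoint from the arcs $I_j'$. For $x\in A$ and $y\notin A$ the kernel is the composition of $e^{rx}$ with a block-diagonal kernel in $(r,y)$. The blocks are: $e^{-ry}$ for $r<0$ and $y$ to the left of $A$; the constant $\gamma$ for $r=0$ and $y=\infty$; and $e^{-ry}$ for $r>0$ and $y$ to the right of $A$. The arcs $I_1',\dots,I_m'$ pass through these blocks in this order, with $y$ decreasing in each. All minors of both factors are thus non-negative, and~\eqref{eq:tp} follows from the Cauchy--Binet formula.
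\end{proof}

So Theorem~\ref{thm:main} recovers the class of~\cite{K}. It also shows that allowing the coefficients to depend on both variables produces no further L\'evy operators. That the coefficients can then be chosen translation-invariant is proved in~\cite{K}, and we do not reprove it.

\subsection{Weighted and regional operators}

If $\nu$ is totally positive, then so is $w_1(x)w_2(y)\nu(dx,dy)$ for all bounded Borel $w_1,w_2\ge0$. In particular, for every Borel set $E\subset\R$ and every $s\in(0,2)$, the form of the regional fractional Laplace operator,
\[
 \frac12\iint_{E\times E}\frac{(f(y)-f(x))(g(y)-g(x))}{|x-y|^{1+s}}\,dx\,dy ,
\]
is the Dirichlet-to-Neumann form of an operator of class $\ops$ with $b=0$.

\subsection{Failure of uniqueness}

The star--triangle transformation gives a counterexample. For a segment $e$ with unit tangent $\mathbf t$, let $\sigma_e$ be $\mathbf t\otimes\mathbf t$ times arc length on $e$. Let $x_1,x_2,x_3\in\T$ be the vertices of an equilateral triangle. Put $\sigma_\triangle=\sqrt3\sum\sigma_e$, summed over its sides, and $\sigma_Y=3\sum\sigma_e$, summed over the radii $[0,x_j]$. With $\alpha=0$, both are of class $\ops$. Any Lipschitz extension of $f$ which is affine on the triangle is harmonic for both. In either case the form is
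\[
 \sum_{i<j}(f(x_i)-f(x_j))(g(x_i)-g(x_j)).
\]
Thus $L\mapsto\E_L$ is not injective. This form has finite rank, so it does not come from any uniformly elliptic coefficient.

\appendix

\section{Proof of the discrete representation theorem}\label{app}

We prove Theorem~\ref{thm:discrete}. To $K\in\Omega$ we attach $2n$ \emph{directions}: the matrices $K_{\cdot i}K_{i\cdot}$ (column $i$ times row $i$) and $E_i=-(\delta_i-\delta_{i+1})(\delta_i-\delta_{i+1})^{\mathsf T}$. They have zero row and column sums, and they are symmetric if $K$ is. Each direction $V$ has rank at most one, so every minor of $K+\lambda V$ is affine in $\lambda$. We call the coefficient of $\lambda$ its \emph{slope}.

\begin{lemma}\label{lem:slope}
Let $K\in\Omega$. Every vanishing circular minor has non-negative slope in every direction. If $K\notin\Omega^+$, then some vanishing circular minor has positive slope in some direction.
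\end{lemma}

\begin{proof}
For $E_i$ the first claim is~\eqref{eq:edge}. Consider $K_{\cdot i}K_{i\cdot}$, and let $M=K_{PQ}$ be singular, of order $m$. If $i$ belongs to $P$ or $Q$, the minor is multiplied by $1+\lambda K_{ii}$, so the slope is zero. Otherwise the slope is $K_{iQ}(\adj M)K_{Pi}$, and we may assume that $M$ has rank $m-1$. All minors of $M$ are circular. Hence $\adj M=\xi\eta^{\mathsf T}$, with $(-1)^j\xi_j\ge0$ and $(-1)^j\eta_j\ge0$. The slope equals $\kappa\,\eta^{\mathsf T}K_{Pi}$, where $\kappa=K_{iQ}\xi$, and we may assume $\kappa\ne0$.

Transposing $K$ if necessary, we may assume that $p_1,\dots,p_s,i,p_{s+1},\dots,p_m,q_m,\dots,q_1$ are in cyclic order for some $0\le s\le m$. Replacing row $j$ of $M$ by $K_{iQ}$ gives the determinant $\kappa\eta_j$, which is a circular minor up to the order of rows. Reordering the rows, we find that $(-1)^s\kappa\,(-1)^j\eta_j$ is non-negative for $j\le s$ and non-positive for $j>s$. So $\eta$ is supported on one side of $s$. Reversing the orientation if necessary, we may assume that $\eta_j=0$ for $j>s$. Then $(-1)^s\kappa>0$.

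Put $P'=(p_1,\dots,p_s)$. The matrix $K_{P'Q}$ has rank $s-1$. Choose a subsequence $Q'$ of $Q$, of length $s-1$, such that $K_{P'Q'}$ has the same rank. The vector $((-1)^j\det K_{P'\setminus p_j,Q'})_{j\le s}$ spans the left kernel of $K_{P'Q'}$. Comparing signs, we see that it is a positive multiple of $(\eta_j)_{j\le s}$. Expanding the circular minor $\det K_{P',(Q',i)}$ along its last column gives $(-1)^s\eta^{\mathsf T}K_{Pi}\ge0$. This proves the first claim.

For the second, choose a vanishing circular minor with the least $m$ and, among those, with the fewest indices between $p_m$ and $q_m$. Then $\xi_m\eta_m=\det K_{P\setminus p_m,Q\setminus q_m}>0$. If $p_m$ and $q_m$ are adjacent, this number is the slope in one of the directions $E_i$. Otherwise take $i$ between them. The slope in the direction $K_{\cdot i}K_{i\cdot}$, multiplied by $\xi_m\eta_m$, equals
\[
 (\kappa\eta_m)(\xi_m\eta^{\mathsf T}K_{Pi})=\det K_{(P\setminus p_m,i),Q}\cdot\det K_{P,(Q\setminus q_m,i)} .
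\]
Both factors are circular minors, and they are positive by minimality.
\end{proof}

Part~\ref{it:dense} of Theorem~\ref{thm:discrete} follows. If $K\in\Omega\setminus\Omega^+$, an arbitrarily small step in a suitable direction stays in $\Omega$ and increases the number of positive circular minors. Finitely many steps lead to $\Omega^+$.

\medskip

Put $N=2n$ and $k=n-1$. A subspace of $\R^N$ is called \emph{positive} (\emph{non-negative}) if it has a basis whose maximal minors, the Pl\"ucker coordinates, are all positive (non-negative). We use two known facts about $k$-dimensional subspaces.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item\label{F1} A non-negative subspace is positive if its Pl\"ucker coordinates on all cyclic intervals of length $k$ are non-zero. This is a special case of the description of positroids by Grassmann necklaces~\cite{P,Oh}.
\item\label{F2} A positive subspace is spanned by the first $k$ columns of a product of matrices $I+t\delta_{l+1}\delta_l^{\mathsf T}$ with $t\ge0$ and $1\le l<N$. This is the agreement of Pl\"ucker and Lusztig positivity for Grassmannians~\cite[Theorem~1.1]{BK}, combined with the Loewner--Whitney factorisation.
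\end{enumerate}

Let $W$ be the space of real vectors in the complex span of $(e^{\ii\vartheta_ml})_{l=1}^N$, where $\vartheta_m=\pi m/n-\pi/2$ and $m=0,\dots,n$. Define $W_0$ in the same way using only $m=1,\dots,n-1$. Their dimensions are $k+2$ and $k$. By Vandermonde's formula, the Pl\"ucker coordinate of either space on $l_1<l_2<\dots$ is a fixed constant times $\prod_{i<j}\sin(\pi(l_j-l_i)/N)$. So both spaces are positive.

For $h\in\R^n$ define $c(h)\in\R^N$ by
\[
 c_{2j-1}=(-1)^j(Kh)_j,\qquad c_{2j}=(-1)^j(h_{j+1}-h_j)\qquad(j=1,\dots,n).
\]
These vectors form a $k$-dimensional space $\mathcal C(K)$, which depends continuously on $K$.

\begin{lemma}\label{lem:positive}
If $K\in\Omega^+$, then $\mathcal C(K)$ is positive.
\end{lemma}

\begin{proof}
First, the Pl\"ucker coordinates on cyclic intervals are non-zero. Suppose that $c(h)$ vanishes on a cyclic interval of length $n-1$ with $m$ odd positions. Then $Kh=0$ on a set $P$ of $m$ consecutive indices, and $h$ is constant on $n-m$ consecutive indices which include $P$. Subtracting this constant, we may assume that $h$ is supported on the remaining set $Q$ of $m$ indices. The matrix $K_{PQ}$ is invertible, because $P$ and $Q$, suitably ordered, form a circular pair. So $h=0$, as needed.

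Now deform $K$ along the sum of all directions:
\[
 K'(t)=K(t)^2-S^2,\qquad K(0)=K,\qquad S=\Bigl(-\sum E_i\Bigr)^{1/2}.
\]
We work on the space of vectors with zero sum, where $S>0$ and $K+K^{\mathsf T}\le0$. The solution is $K(t)=-Z'(t)Z(t)^{-1}$, with $Z(t)=\cosh(tS)-S^{-1}\sinh(tS)K$. Explicitly,
\[
 K(t)=-S\coth(tS)+\frac S{\sinh(tS)}\bigl(S\coth(tS)-K\bigr)^{-1}\frac S{\sinh(tS)} .
\]
It exists for all $t>0$ and converges to $-S$ as $t\to\infty$. It stays in $\Omega^+$. Indeed, at a first exit time, Lemma~\ref{lem:slope} would give a vanishing circular minor with positive derivative, although this minor was positive before.

For $h_j=e^{2\pi\ii mj/n}$ with $1\le m\le n-1$, we have $Sh=2\sin(\pi m/n)h$. The vector $c(h)$ associated with $-S$ is then a non-zero multiple of $(e^{\ii\vartheta_ml})_l$. Thus $\mathcal C(-S)=W_0$, and $\mathcal C(K(t))$ is positive for large $t$. The set of $t\ge0$ for which it is positive is open. It is also closed, by~\ref{F1} and the first paragraph. Hence it contains $0$.
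\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discrete}\ref{it:fill}]
Identify the plane with $\mathbb C$, and write $[\zeta,\zeta']=\operatorname{Im}(\bar\zeta\zeta')$. For $c\in\R^N$ put $e(c)=\sum c_l\ii^l$. Note that $e$ vanishes on $\mathcal C(K)$. By Lemma~\ref{lem:positive} and~\ref{F2}, $\mathcal C(K)$ is spanned by the first $k$ columns $y_1,\dots,y_k$ of a product $X_1\cdots X_r$ of matrices as in~\ref{F2}. Let $Y_j=X_1\cdots X_j$, $Y_0=I$ and $e_l^j=e(Y_j\delta_l)$. We claim that
\begin{equation}\label{eq:turn}
 [e_l^j,e_{l+1}^j]\ge0\qquad(0\le j\le r,\ 1\le l<N).
\end{equation}

The space $W$ is spanned by $W_0$ and the real and imaginary parts of $(\ii^l)_l$, and the last two vectors are orthogonal to $y_1,\dots,y_k$. Let $\mathbf w$ be the exterior product of a basis of $W$, with sign chosen so that its coordinates are positive. The determinant of inner products is block triangular, and so
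\[
 \langle y_1\wedge\dots\wedge y_k\wedge y\wedge y',\mathbf w\rangle=\kappa\,[e(y),e(y')]\qquad(y,y'\in\R^N)
\]
for a constant $\kappa$. Take $y=Y_j\delta_l$ and $y'=Y_j\delta_{l+1}$. The product on the left is the image under $Y_j$ of the exterior product of $\delta_l\wedge\delta_{l+1}$ with the first $k$ columns of $X_{j+1}\cdots X_r$. Its coordinates are non-negative, because all these matrices have non-negative minors and $l,l+1$ are adjacent. For $j=0$ it is non-zero, since $\mathcal C(K)$ is positive, and $[e_l^0,e_{l+1}^0]=1$. Thus $\kappa>0$, and~\eqref{eq:turn} follows.

Given $h$, put $c^j=Y_j^{-1}c(h)$. Let $\Gamma_j$ be the polygon which starts at $h_1\in\mathbb C$ and has consecutive sides $c_l^je_l^j$, with side $l$ parametrised linearly by $A_l$. It is closed, because the sides add up to $e(c(h))=0$. The sides of $\Gamma_0$ are $-\ii(Kh)_1$, $h_2-h_1$, $-\ii(Kh)_2$, and so on. So $\Gamma_0$ has the boundary behaviour required of $u_h+\ii v_h$. The polygon $\Gamma_r$ is a point, because $e_l^r=0$ for $l\le k$ and $c_l^r=0$ for $l>k$.

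Fix radii $1=R_0>\dots>R_r>0$. Let $U=u_h+\ii v_h$ be equal to $\Gamma_j$ on the circle of radius $R_j$, affine along radii between consecutive circles, and constant in the central disc. It is Lipschitz and linear in $h$.

Consider the $j$th annulus. Let $X_j=I+t\delta_{l+1}\delta_l^{\mathsf T}$, and write $c=c^{j-1}$, $e_l=e_l^{j-1}$. Passing from $\Gamma_{j-1}$ to $\Gamma_j$ moves only the vertex between sides $l$ and $l+1$, and it moves it by $tc_le_{l+1}$. In the sector over $A_{l+1}$ the image of $U$ therefore lies in a line. In the sector over $A_l$,
\[
 U=\mathrm{const}+\tau c_l(e_l+ste_{l+1}),
\]
where $\tau\in[0,1]$ runs along the arc and $s\in[0,1]$ runs inwards. These coordinates are positively oriented, and the Jacobian is $\tau tc_l^2[e_l,e_{l+1}]\ge0$. In the other sectors $U$ does not depend on the radius. So, off finitely many curves, $p\cdot q\ge0$ for all $h$; that is, $|p-q|\le|p+q|$.

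At each such point, $p+q\mapsto p-q$ is therefore a well-defined linear contraction on the subspace formed by the vectors $p+q$, $h\in\R^n$. Extending it by zero on the orthogonal complement gives a measurable field $T$ satisfying~\eqref{eq:T}.

For symmetric $K$ we use the classical rectangle tiling~\cite{BSST} instead. By~\cite[Theorem~4]{CIM}, every symmetric matrix in $\Omega$ is minus the response matrix of a resistor network embedded in the disc, with its $n$ boundary nodes in cyclic order. Thicken the network, so that $\cD$ is cut into Lipschitz cells corresponding to its vertices, edges and faces. Let the cell of the $j$th node meet $\T$ in $A_{2j-1}$, and let the arcs $A_{2j}$ belong to face cells.

On vertex cells let $u_h$ be the potential with boundary values $h$. On face cells let $v_h$ be the conjugate potential, which exists by Kirchhoff's law; its increment across an edge is the current in that edge. Parametrise the cell of an edge of conductance $\gamma$ by an orientation-preserving bi-Lipschitz map from the unit square, with $s$ running along the edge. There we put $u_h+\ii v_h=\mathrm{const}+\Delta u\,(s+\ii\gamma t)$, where $\Delta u$ is the potential difference. Extend $u_h$ to face cells and $v_h$ to vertex cells as Lipschitz functions, linearly in $h$.

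The boundary conditions hold by the definition of the response matrix. On vertex cells $p=0$, and we take $T=-I$. On face cells $q=0$, and we take $T=I$. On edge cells $q=\sigma p$, where $\sigma$ is the image of $\gamma I$ under~\eqref{eq:push}, and we take $T=(I-\sigma)(I+\sigma)^{-1}$. This field is symmetric and has norm at most $1$.
\end{proof}

\end{document}
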